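\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\Spread}{\textsc{Spread}}
\newcommand{\Merge}{\textsc{Merge}}
\newcommand{\E}{\mathbf{E}}

\title{Subquadratic Gossip on Dynamic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the gossip problem, $k$ tokens that start at arbitrary nodes of an $n$-node network have to reach every node. A static connected network needs only $O(n+k)$ rounds. If the edges may change in every round, subject only to connectivity, then the best known distributed protocol that just stores, copies and forwards tokens is flooding, which takes $O(nk)$ rounds. Flooding is nearly optimal against a strongly adaptive adversary. For an oblivious adversary, which fixes the graphs in advance, Augustine, Avin, Liaee, Pandurangan, and Rajaraman [DISC16] left open whether a distributed protocol can do significantly better than $O(n^2)$ rounds when $k=n$.

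This paper answers the question affirmatively. For every $k\leq n$, we give a randomized distributed token-forwarding protocol that finishes in $O(n\sqrt{k}\log^5 n)$ rounds with high probability, from every initial placement and on every sequence of connected graphs. If the tokens start at a single node, $O(n\sqrt{k}\log n)$ rounds suffice. In each round, a node broadcasts one $O(\log n)$-bit status message and then at most one token. For $k=n$, a bound of $\widetilde O(n^{3/2})$ was previously known only for centralized algorithms. The analysis resembles the energy method of Shimizu and Shiraga for killed random walks on dynamic graphs, but concerns a flow of tokens that is absorbed at a random set of nodes.
\end{abstract}

\tableofcontents

\section{Introduction}

Gossip, also called token dissemination, is a basic communication task. There are $k$ pieces of information, called \emph{tokens}, and each is initially known to at least one of $n$ nodes. In every synchronous round, an edge can carry one token in each direction. The task is complete when every node knows every token. The case $k=n$ allows the nodes to compute any function of their inputs. A protocol is \emph{token-forwarding} if it only stores, copies and forwards tokens, and never splits or combines them. On a static connected graph, pipelining solves the problem in $O(n+k)$ rounds.

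Kuhn, Lynch, and Oshman~\cite{KLO10} studied gossip on a \emph{dynamic} graph, that is, a sequence $(G_t)_{t\geq1}$ of connected graphs on a common vertex set. Flooding one token still takes at most $n-1$ rounds, so $O(nk)$ rounds suffice. Pipelining, however, breaks down. Suppose that one node holds all tokens, and that every node sends each neighbor the first token, in a fixed order, that the neighbor lacks. Let $G_t$ be a star whose center cycles through the other $n-1$ nodes, as in the example of Avin, Kouck\'y, and Lotker~\cite{AKL18}. In each round only the center learns anything, and it learns one token. Hence this rule needs $(n-1)k$ rounds. Dutta, Pandurangan, Rajaraman, Sun, and Viola~\cite{DPRSV13} proved that every token-forwarding algorithm needs $\Omega(nk/\log n)$ rounds against a \emph{strongly adaptive} adversary, which picks $G_t$ after seeing the tokens that the nodes are about to broadcast.

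That lower bound does not apply to an \emph{oblivious} adversary, which fixes the whole sequence without seeing the random choices of the protocol. Augustine, Avin, Liaee, Pandurangan, and Rajaraman~\cite{AALPR16} examined this setting for $k=n$. They gave a centralized algorithm with $\widetilde O(n^{3/2})$ rounds and superlinear lower bounds for some natural distributed protocols. They left the following question open.
\begin{quote}
\emph{Is there a distributed token-forwarding protocol that needs significantly fewer than $n^2$ rounds against every oblivious adversary?}
\end{quote}
To our knowledge, every such protocol known so far restricts either the initial placement of the tokens or the sequence of graphs. Section~\ref{sec:related} describes these results.

\subsection{Our results}

We answer the question with no restriction of either kind. A round of our protocols has two steps. Each node first broadcasts $O(\log n)$ control bits to its current neighbors. It then broadcasts at most one token, together with $O(\log n)$ further control bits. Nodes know $n$ and $k$, but they know nothing in advance about the graphs or about the tokens of other nodes. This is less communication than the distributed protocols of~\cite{DPRSV13,AALPR16} use. There, two neighbors first sample from the difference of their token sets, and a node may then send different tokens on different edges.

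Throughout, ``with high probability'' means with probability at least $1-n^{-\gamma}$ for an arbitrary constant $\gamma$. Implicit constants in running times may depend on $\gamma$. The benchmark is the following.

\begin{proposition}[\cite{KLO10}]\label{prop:flood}
On any sequence of connected graphs, flooding solves gossip in $O(nk)$ rounds.
\end{proposition}

\paragraph*{Single source.}
We begin with the case in which one node holds all tokens, as in the example above.

\begin{theorem}[Main result 1]\label{thm:main1}
Let $k\leq n$, and suppose that all tokens start at one node. There is a distributed token-forwarding protocol that, on every fixed sequence of connected graphs, solves gossip in $O(n\sqrt k\log n)$ rounds with high probability.
\end{theorem}

\paragraph*{Arbitrary initial placement.}
The general case costs only additional logarithmic factors. A token may start at any nonempty set of nodes.

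\begin{theorem}[Main result 2]\label{thm:main2}
Let $k\leq n$. There is a distributed token-forwarding protocol that, for every initial placement of the tokens and every fixed sequence of connected graphs, solves gossip in $O(n\sqrt k\log^5 n)$ rounds with high probability.
\end{theorem}

We do not prove a matching lower bound. The proofs use both the obliviousness of the adversary and the status step at the start of a round.

\subsection{Examples}

Table~\ref{tbl} compares the two theorems with earlier upper bounds.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Type of algorithm & Restriction & Rounds & Reference\\ \hline\hline
Centralized, offline & none & $O((n+k)\log^2 n)$ & \cite{DPRSV13}\\
Centralized, offline, broadcast only & none & $O(n\sqrt{k\log n})$ & \cite{DPRSV13}\\
Centralized, online & $k=n$ & $\widetilde O(n^{3/2})$ & \cite{AALPR16}\\ \hline
Distributed & none & $O(nk)$ & \cite{KLO10}\\
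Distributed & well-mixed placement & $O((n+k)\log n\log k)$ & \cite{DPRSV13}\\
Distributed & paths-respecting, $k=n$ & $\widetilde O(n^{5/3})$ & \cite{AALPR16}\\ \hline
Distributed & single source & $O(n\sqrt k\log n)$ & Theorem~\ref{thm:main1}\\
Distributed & none & $O(n\sqrt k\log^5 n)$ & Theorem~\ref{thm:main2}\\ \hline
\end{tabular}
\caption{Token-forwarding gossip against an oblivious adversary, for $k\leq n$. An offline algorithm knows all future graphs. A centralized online algorithm knows the current graph and the token sets of all nodes.}
\label{tbl}
\end{table}

\paragraph*{All-to-all gossip.}
For $k=n$, Theorem~\ref{thm:main2} lowers the distributed bound from $O(n^2)$ to $O(n^{3/2}\log^5n)$. Up to logarithmic factors, this equals the centralized bound of~\cite{AALPR16}.

\paragraph*{Fewer or more tokens.}
Theorem~\ref{thm:main2} improves on flooding as soon as $k=\omega(\log^{10}n)$. For every $k\leq n$, it is within logarithmic factors of the bound in~\cite{DPRSV13} for offline algorithms in which a node broadcasts one token per round. If $n<k\leq n^{O(1)}$ and the tokens are numbered $1,\dots,k$, then handling $n$ tokens at a time gives $O(k\sqrt n\log^5n)$ rounds.

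\paragraph*{Graphs that last two rounds.}
In the model of~\cite{KLO10}, a round consists of a single broadcast. Both theorems hold in that model if the graph changes only after even-numbered rounds, since our two steps can then be run as two rounds.

\subsection{Proof overview}\label{sec:overview}

Our proof resembles the analysis of random walks on dynamic graphs by Shimizu and Shiraga~\cite{SS21}. They consider reversible transition matrices with a common stationary distribution $\pi$, and they kill the walk at a target vertex. In each step, the $\ell^2(\pi)$-norm of the surviving mass drops by an amount that is controlled by a static property of the current matrix, namely its hitting time. All steps share the same norm, so these losses accumulate however the graph changes.

We too have one quadratic energy for all rounds, an absorbing boundary, and a static estimate for each graph. With a single absorbing vertex, their scheme gives the $O(n^2)$ hitting time of the Metropolis walk~\cite{SS21}, which is too slow for us. We absorb at many random nodes.

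\paragraph*{Transport (Section~\ref{sec:transport}).}
Choose each node as a \emph{landmark} with probability $q$. The adversary does not see this choice. Hence, in every $G_t$, every node is within distance $\rho\approx(\log n)/q$ of a landmark. Now declare some landmarks to be sources and the rest to be sinks. Whatever the division is, some source lies within distance $2\rho+1$ of some sink.

Sources emit \emph{particles}, each carrying one token, and sinks absorb them. Every other node buffers at most $H=4\rho+2$ particles and passes them toward neighbors with emptier buffers. The energy is half the sum of the squared buffer sizes. Along a short path from a source to a sink, the moves of one round dissipate energy at least $H/2$. This is the counterpart of the lower bound of order $H^2/\rho$ for the Dirichlet form of a function that falls by $H$ along a path of length $O(\rho)$. An emitted particle supplies energy at most $H$. This gives the following key lemma.

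\begin{lemma}\label{lem:throughput_intro}
Suppose that, in each of $T$ consecutive rounds, a source and a sink both exist and every node is within distance $\rho$ of a source or a sink. Then the sinks absorb at least $T/2-nH$ particles during these rounds.
\end{lemma}

Thus, after a start-up cost of $O(n\rho)$ rounds, particles arrive at a constant rate. We cannot control which sinks receive them.

\paragraph*{Single source (Section~\ref{sec:single}).}
A source puts an independent, uniformly random token into each particle. The particles move without regard to their contents, so every sink receives independent samples. After $O(k\log n)$ samples, a sink knows all tokens and becomes a source itself. It therefore does not matter which sinks are served first. All landmarks know all tokens after $O(n\rho+qnk\log n)$ rounds. Each token then needs only $\rho$ rounds of flooding from the landmarks. We take $q=1/\sqrt k$.

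\paragraph*{Arbitrary initial placement (Section~\ref{sec:general}).}
Short floods move all tokens to $\widetilde O(\sqrt k)$ random \emph{centers}. Applying Theorem~\ref{thm:main1} to each center would pay the start-up cost too often, so we first halve the number of centers repeatedly. In one halving step, each center runs the transport only until enough of its particles have arrived at the new centers. The landmark density is proportional to the current number of centers, which makes every step cost $\widetilde O(n\sqrt k)$ rounds.

Duplicates are the main difficulty here. If each step multiplied the number of copies of a token by a constant larger than one, the total loss would be polynomial. We thin the arriving particles so that the number of copies changes by a factor of only $1\pm O(1/\log n)$ per step.

\subsection{Related work}\label{sec:related}

\paragraph*{Gossip on dynamic graphs.}
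Haeupler and Kuhn~\cite{HK12} extended the lower bound of~\cite{DPRSV13} to several variants of the model. On the positive side, Dutta et al.~\cite{DPRSV13} analyzed the protocol in which neighbors exchange a random token from the symmetric difference of their sets. It is nearly linear if every node initially holds every token independently with constant probability. Augustine et al.~\cite{AALPR16} showed that a closely related protocol, \textsc{RandDiff}, needs $\widetilde\Omega(n^{3/2})$ rounds against some oblivious adversary. They also showed that it takes $\widetilde O(n^{5/3})$ rounds on a restricted class of sequences, which they call paths-respecting. Das Sarma, Molla, and Pandurangan~\cite{DMP15} improved on flooding for rapidly mixing regular graphs. Dinitz, Fineman, Gilbert, and Newport~\cite{DFGN22} did so for randomly perturbed sequences. Network coding gives $O(n+k)$ rounds when messages are long enough to hold a coefficient for every token~\cite{Hae11}, and Haeupler and Karger~\cite{HK11} treat shorter messages.Two parts of our protocols come from this literature. Finishing with short floods from random nodes appears in~\cite{DMP15} and in the offline broadcast algorithm of~\cite{DPRSV13}. Collecting the tokens at a few nodes first appears in~\cite{AALPR16,AKKMP19}.

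\paragraph*{Local balancing.}
Moving packets from fuller to emptier buffers, with a quadratic potential in the analysis, is a classical technique. It underlies the Slide protocol of Afek et al.~\cite{Slide97}, the load balancing of Aiello et al.~\cite{AAMR93}, and the routing of Awerbuch and Leighton~\cite{AL94}. Pairing a node with its highest and lowest neighbors is similar to a rule of Nedi\'c et al.~\cite{NOOT09}. To sustain a flow across a path of length $n$, these methods fill buffers of height about $n$, which already takes order $n^2$ rounds. What is new here is the use of hidden landmarks as repeaters of random samples, which shortens the relevant paths, together with the merging of centers.

\paragraph*{Random walks on dynamic graphs.}
Simple random walks can have exponential hitting times on dynamic graphs~\cite{AKL18}. Sauerwald and Zanetti~\cite{SZ19} proved polynomial bounds when the degrees do not change. Shimizu and Shiraga~\cite{SS21} treated all reversible chains with a common stationary distribution. Our analysis resembles their method but uses none of their theorems.

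\section{Notations and definitions}\label{sec:notation}

Let $V$ be the set of nodes, with $|V|=n$, and let $1\leq k\leq n$. A sequence $(G_t)_{t\geq1}$ of connected graphs on $V$ and an initial placement of the tokens are fixed before the protocol starts. Nodes have distinct identifiers and tokens have distinct names, all of $O(\log n)$ bits. Nodes know $n$ and $k$, start together, and have private random bits. In round $t$, each node broadcasts twice to its neighbors in $G_t$. Both messages contain $O(\log n)$ control bits. The second may depend on the first messages received, and it may also contain one token.

Put $\Lambda=\lceil\beta\ln n\rceil$, where $\beta\geq6$ is a constant. An event is \emph{negligible} if its probability is at most $n^{O(1)}e^{-\Omega(\Lambda)}$, with implicit constants that do not depend on $\beta$. A union of $n^{O(1)}$ negligible events is negligible, and it has probability at most $n^{-\gamma}$ once $\beta$ is large enough. We assume that $n$ is large in terms of $\beta$, since Proposition~\ref{prop:flood} covers bounded $n$. In particular, $\Lambda\geq4$ and $\Lambda^2\sqrt n\leq n$, and the running times in Theorems~\ref{thm:main1} and~\ref{thm:main2} are below $n^2$.

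To \emph{flood} a message means that every node knowing it broadcasts it in every round. Let $F_{t,r}(v)$ be the set of nodes that know the message after a flood from $v$ in rounds $t+1,\dots,t+r$. Let $B_{t,r}(v)=\{u:v\in F_{t,r}(u)\}$. A set $L\subseteq V$ is \emph{$\rho$-dense} if, for all $v\in V$ and $0\leq t\leq n^2$, it meets each of the following three sets:
\[
F_{t,\rho}(v),\qquad B_{t,\rho}(v),\qquad \{u:\mathrm{dist}_{G_{t+1}}(u,v)\leq\rho\}.
\]
A \emph{$q$-sample} is a set that contains each node independently with probability $q$.

Appendix~\ref{app:tools} proves three standard tools. The nodes can agree on a minimum in $n$ rounds (Lemma~\ref{lem:reach}). A $q$-sample is $\lceil\Lambda/q\rceil$-dense (Lemma~\ref{lem:dense}). The nodes can count objects up to a factor $1\pm1/\Lambda$ in $n\Lambda^3$ rounds (Lemma~\ref{lem:count}).

\section{Transport of particles}\label{sec:transport}

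Fix an integer $\rho\geq1$ and put $H=4\rho+2$. Fix a set of \emph{terminals}, and call all other nodes \emph{relays}. In each round, every terminal is either a \emph{source} or a \emph{sink}, and it may change its role between rounds. Every relay has a stack of particles, which is initially empty. The \emph{height} of a node at the start of a round is
\[
h(v)=\begin{cases}
H&\text{if $v$ is a source},\\
0&\text{if $v$ is a sink},\\
\text{the size of the stack of $v$}&\text{if $v$ is a relay}.
\end{cases}
\]
Order the nodes by height, breaking ties by identifier, and denote this order by $\preceq$. One round of the \emph{transport} is as follows.
\begin{enumerate}
\item Each node $v$ broadcasts its identifier and its height. It then determines its largest neighbor $\hi(v)$ and its smallest neighbor $\lo(v)$ with respect to $\preceq$.
\item Each node $v$ broadcasts the identifiers of $v$, $\hi(v)$ and $\lo(v)$. If $h(v)\geq2$, it also offers a particle. A relay offers the top of its stack, and a source offers a new particle.
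\end{enumerate}
An ordered pair $(u,v)$ of neighbors is a \emph{move} if
\[
\lo(u)=v,\qquad \hi(v)=u,\qquad h(u)-h(v)\geq2 .
\]
Both endpoints can check this condition. In a move, the particle offered by $u$ leaves $u$. It is pushed on the stack of $v$ if $v$ is a relay, and it is \emph{absorbed} if $v$ is a sink. All other offers have no effect.

Each node sends at most one particle and receives at most one particle per round, and no particle is ever duplicated. A sender has height at least $2$ and a receiver has height at most $H-2$. So heights stay in $\{0,\dots,H\}$, sinks never send, and sources never receive.

\subsection{Key lemma}

Define the energy
\[
\Phi=\frac12\sum_{v\text{ relay}}h(v)^2 .
\]
It depends neither on the current graph nor on the roles of the terminals.

\begin{lemma}\label{lem:energy}
Consider a round in which a source and a sink both exist and every node is within distance $\rho$ of a terminal. Let $I$ be the number of moves that start at a source. Let $\Phi$ and $\Phi'$ be the energies before and after the round. Then
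\[
\Phi'-\Phi\leq HI-\frac H2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of moves. For a relay $v$, let $\delta(v)\in\{-1,0,1\}$ be the change of its height. Since $\delta(v)^2$ is at most the number of moves involving $v$, we have $\frac12\sum_v\delta(v)^2\leq|\mathcal M|$.

Next consider $\sum_{v\text{ relay}}h(v)\delta(v)$. A move $(u,v)$ contributes $h(v)$ to this sum through its receiver. This is also true when $v$ is a sink, because then $h(v)=0$. Through its sender, the move contributes $-h(u)$ if $u$ is a relay, and $0=-h(u)+H$ if $u$ is a source. Therefore
\begin{equation}\label{eq:energy}
\Phi'-\Phi=\sum_{v\text{ relay}}\Bigl(h(v)\delta(v)+\frac{\delta(v)^2}2\Bigr)
\leq HI-\sum_{(u,v)\in\mathcal M}\bigl(h(u)-h(v)-1\bigr).
\end{equation}
Say that a pair $(u,v)$ \emph{crosses} an integer $j$ if $h(u)>j>h(v)$. A move $(u,v)$ crosses exactly $h(u)-h(v)-1$ integers. By \eqref{eq:energy}, it suffices to find $H/2$ integers that are each crossed by some move.

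We first show that an integer $j$ that is crossed by a pair of neighbors is also crossed by a move. Number the nodes $1,\dots,n$ in the order $\preceq$. Among the pairs $(u,v)$ of neighbors that cross $j$, choose one for which the number of $u$ minus the number of $v$ is largest. The pairs $(u,\lo(u))$ and $(\hi(v),v)$ also cross $j$. By maximality, $\lo(u)=v$ and $\hi(v)=u$. Moreover $h(u)-h(v)\geq2$, so $(u,v)$ is a move.

Now let $V_1$ be the set of nodes within distance $\rho$ of a source, and let $V_0$ be the set of nodes within distance $\rho$ of a sink. These sets are nonempty and cover $V$. As the graph is connected, they intersect or are joined by an edge. Hence there is a path from a source to a sink with at most $2\rho$ internal vertices. The height along this path starts at $H$ and ends at $0$. So every $j\in\{1,\dots,H-1\}$ is either the height of an internal vertex or is crossed by two consecutive vertices. At least $H-1-2\rho=H/2$ integers are of the second kind, and each of them is crossed by a move.
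\end{proof}

\subsection{Lower bound of throughput}

\begin{lemma}[Precise statement of Lemma~\ref{lem:throughput_intro}]\label{lem:throughput}
Run the transport for $T$ rounds, starting from empty stacks. If the assumptions of Lemma~\ref{lem:energy} hold in each of these rounds, then at least $T/2-nH$ particles are absorbed.
\end{lemma}

\begin{proof}
The energy starts at $0$ and is never negative. Summing Lemma~\ref{lem:energy} over the rounds shows that at least $T/2$ particles leave the sources. At the end, the stacks hold at most $nH$ of them. All others have been absorbed.
\end{proof}

\section{Gossip from a single source}\label{sec:single}

\subsection{Key lemma}

Suppose that a node $c$ holds a list of $\kappa\geq1$ tokens, possibly with repetitions, where $\kappa\leq n^2$. Suppose that all nodes know $c$ and $\kappa$. Let $L$ be a set of landmarks, where each node knows whether it belongs to $L$. Put $Q=\kappa\Lambda$.

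For an integer $A\geq1$, the procedure $\Spread(c,L,\rho,A)$ runs the transport for $2(nH+A)$ rounds. It starts from empty stacks, uses the terminals $L\cup\{c\}$, and follows two rules.
\begin{itemize}
\item The node $c$ is always a source. Every other landmark is a sink until it has absorbed $Q$ particles, and is a source from then on.
\item Whenever a source offers a new particle, it draws a \emph{label} $i\in\{1,\dots,\kappa\}$ uniformly and independently. The particle carries $i$ and the $i$-th entry of the list. If the source does not have this entry, the particle carries only the label.
\end{itemize}
For $v\in L\setminus\{c\}$, let $a(v)$ be the number of particles that $v$ absorbs.

\begin{lemma}\label{lem:spread}
Fix the starting round, the node $c$ and its list, the integer $A$, and a $\rho$-dense set $L$. Assume that the procedure ends by round $n^2$. Then the following hold.
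\begin{enumerate}[label=(\roman*)]
\item The numbers $a(v)$ are deterministic. They satisfy $a(v)\leq Q$ and
\[
\sum_{v\in L\setminus\{c\}}a(v)\geq\min\bigl\{A,\ Q\,|L\setminus\{c\}|\bigr\}.
\]
\item The labels of the absorbed particles are independent and uniform.
\item Outside a negligible event, every particle carries the entry given by its label, and every $v$ with $a(v)=Q$ holds the whole list.
\end{enumerate}
\end{lemma}

\begin{proof}
Heights, moves and changes of role never depend on labels. So the trajectories of all particles are deterministic. Different particles receive independent labels, and each particle is absorbed at most once. This proves (ii) and the first claim of (i).

A sink absorbs at most one particle per round and stops at $Q$, so $a(v)\leq Q$. If some round has no sink, then $a(v)=Q$ for all $v\in L\setminus\{c\}$. Otherwise Lemma~\ref{lem:throughput} applies with $T=2(nH+A)$, and at least $A$ particles are absorbed. This proves (i).

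By (ii), a node with $a(v)=Q$ misses a given label with probability $(1-1/\kappa)^{\kappa\Lambda}\leq e^{-\Lambda}$. So, outside an event of probability at most $n\kappa e^{-\Lambda}$, every such node receives all labels. In that case, induction over the rounds shows that every source holds the whole list and every particle carries its entry. This proves (iii).
\end{proof}

\subsection{Upper bound of dissemination time}

\begin{theorem}[Precise statement of Theorem~\ref{thm:main1}]\label{thm:single}
Suppose that a node $c$ holds a list of $\kappa\leq k$ tokens and that all nodes know $c$ and $\kappa$. Outside a negligible event, the list can be delivered to every node in $O(n\sqrt k\,\Lambda)$ rounds.
\end{theorem}

\begin{proof}
We may assume $\kappa\geq1$. Let $L$ be a $q$-sample with $q=1/\sqrt k$, and put $\rho=\lceil\Lambda\sqrt k\rceil$. Since $q\geq\Lambda/n$, Lemma~\ref{lem:dense} shows that, outside a negligible event, $L$ is $\rho$-dense and $|L|\leq2n/\sqrt k$.

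Run $\Spread(c,L,\rho,A)$ with $A=Q\lceil2n/\sqrt k\rceil$. By Lemma~\ref{lem:spread}(i), $a(v)=Q$ for all $v\in L\setminus\{c\}$. By Lemma~\ref{lem:spread}(iii), all landmarks now hold the list, outside a negligible event.

Then, for $i=1,\dots,\kappa$ in turn, flood the $i$-th entry for $\rho$ rounds. As $L$ meets every set $B_{t,\rho}(v)$, each of these floods reaches every node. The total number of rounds is
\[
2nH+2A+\kappa\rho=O\bigl(n\sqrt k\,\Lambda+k^{3/2}\Lambda\bigr)=O\bigl(n\sqrt k\,\Lambda\bigr).\qedhere
\]
\end{proof}

The source can announce its identifier and the length of its list in $n$ rounds, so Theorem~\ref{thm:main1} follows.

\section{Gossip from an arbitrary initial placement}\label{sec:general}

A \emph{configuration} consists of a set $C$ of \emph{centers} and a list of tokens at each center. Lists may be empty and may contain repetitions. Let $\kappa_c$ be the length of the list of $c$. For a set $X$ of tokens, let $y(X)$ be the number of entries, over all lists, that belong to $X$. Put
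\[
\sigma=\Lambda^2\sqrt k,\qquad\epsilon=1/\Lambda .
\]
Our assumptions on $n$ give $\sigma\leq n$ and $\epsilon\leq1/4$.

\subsection{Key lemma}

For $8\Lambda\leq m\leq4\Lambda\sqrt k$, the procedure $\Merge(m)$ replaces a configuration by a new one with centers $C'$. Its parameters are
\[
q=\frac m\sigma,\qquad p=\frac{\sigma}{2n},\qquad\rho=\Bigl\lceil\frac\Lambda q\Bigr\rceil .
\]
Note that $\Lambda/n\leq q\leq1$ and $p\leq1$.
\begin{enumerate}
\item Draw a $q$-sample $L$. Each node of $L$ joins $C'$ independently with probability $p$ and starts an empty new list.
\item Go through the old centers with nonempty lists in order of identifier. The next such center $c$ and the number $\kappa_c$ are announced in $n$ rounds by Lemma~\ref{lem:reach}. For each $c$, put $Q_c=\kappa_c\Lambda$ and do the following.
\begin{enumerate}
\item Run $\Spread(c,L,\rho,A_c)$ on the old list of $c$, with $A_c=\lceil\Lambda Q_c/p\rceil$.
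\item Let $N_c$ be the number of particles that nodes of $C'$ absorbed in this run. Compute an estimate $\widehat N_c$ of it by Lemma~\ref{lem:count}.
\item Keep each of these $N_c$ particles independently with probability $\min\{1,\kappa_c/\widehat N_c\}$. The token of a kept particle is appended to the new list of the node that absorbed it.
\end{enumerate}
\item Discard the old lists.
\end{enumerate}
Let $y'(X)$ denote the value of $y(X)$ in the new configuration.

\begin{lemma}\label{lem:merge}
Fix a starting round and a configuration with $|C|\leq2m$ and $\sum_c\kappa_c\leq128k\Lambda^3$. Then $\Merge(m)$ takes $O(n\sqrt k\,\Lambda^3+mn\Lambda^3)$ rounds. Assume that it ends by round $n^2$. For every fixed set $X$ of tokens with $y(X)\geq\Lambda^3$, outside a negligible event,
\[
|C'|\leq m\qquad\text{and}\qquad|y'(X)-y(X)|\leq4\epsilon\,y(X).
\]
\end{lemma}

\begin{proof}
\emph{Running time.} The center $c$ uses $2nH+2A_c+O(n\Lambda^3)$ rounds. Since $H=O(\Lambda\sigma/m)$, the terms $2nH$ add up to $O(n\Lambda\sigma)=O(n\sqrt k\,\Lambda^3)$. Since $A_c\leq1+2n\kappa_c/\sqrt k$, the terms $2A_c$ add up to $O(m+n\sqrt k\,\Lambda^3)$. This gives the stated bound. Note that the starting round of each run of $\Spread$ is determined by the old configuration.

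\emph{Number of new centers.} The set $C'$ is a $pq$-sample, and its expected size is $pqn=m/2\geq4\Lambda$. By Lemma~\ref{lem:chernoff}, the event $|C'|>m$ is negligible.

\emph{Number of arrivals.} By Lemma~\ref{lem:dense}, outside a negligible event, $L$ is $\rho$-dense and
\[
|L|\geq\frac{qn}2\geq\frac{4\Lambda n}\sigma=\frac{2\Lambda}p .
\]
Fix such a set $L$. Then $|L\setminus\{c\}|\geq\Lambda/p$ for every $c$. Let $a_c(v)$ be the number of particles that $v$ absorbs in the run for $c$. By Lemma~\ref{lem:spread}(i), these numbers are now deterministic, and
\[
0\leq a_c(v)\leq Q_c,\qquad\sum_v a_c(v)\geq\frac{\Lambda Q_c}p .
\]
In particular, they do not depend on $C'$. Hence $N_c/Q_c=\sum_{v\in C'\setminus\{c\}}a_c(v)/Q_c$ is a sum of independent variables in $[0,1]$, with mean at least $\Lambda$. By Lemma~\ref{lem:chernoff}, we have $N_c\geq\Lambda Q_c/2$ outside a negligible event. Also $N_c\leq nQ_c\leq n^3$, so Lemma~\ref{lem:count} applies. Thus, outside a negligible event, every $c$ with $\kappa_c\geq1$ satisfies
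\begin{equation}\label{eq:estimate}
(1-\epsilon)N_c\leq\widehat N_c\leq(1+\epsilon)N_c\qquad\text{and}\qquad\widehat N_c\geq\kappa_c .
\end{equation}

\emph{Number of copies.} Fix $L$, $C'$ and all estimates so that \eqref{eq:estimate} holds. None of them depends on the labels, so the labels are still independent and uniform. Let $y_c(X)$ be the number of entries of the old list of $c$ that belong to $X$. Let $Z$ be the number of kept particles whose label points to an entry in $X$. Then $Z$ is a sum of independent Bernoulli variables, one for each particle absorbed in $C'$, and
\[
\E[Z]=\sum_{c:\,\kappa_c\geq1}N_c\cdot\frac{\kappa_c}{\widehat N_c}\cdot\frac{y_c(X)}{\kappa_c}
=\sum_{c:\,\kappa_c\geq1}\frac{N_c}{\widehat N_c}\,y_c(X).
\]
By \eqref{eq:estimate}, this lies between $(1-\epsilon)y(X)$ and $(1+2\epsilon)y(X)$. Lemma~\ref{lem:chernoff} with $\delta=\epsilon$ shows that
\[
(1-\epsilon)^2\,y(X)\leq Z\leq(1+\epsilon)(1+2\epsilon)\,y(X),
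\]
except with probability at most $2e^{-\epsilon^2y(X)/3}\leq2e^{-\Lambda/3}$. These inequalities imply $|Z-y(X)|\leq4\epsilon\,y(X)$. Finally, Lemma~\ref{lem:spread}(iii) gives $y'(X)=Z$ outside a negligible event.
\end{proof}

\subsection{Upper bound of dissemination time}

Let $\ell\geq0$ be the smallest integer with $4\cdot2^\ell\geq\sqrt k$. For $0\leq j\leq\ell$, put $m_j=4\Lambda\cdot2^{\ell-j}$. Then
\[
\Lambda\sqrt k\leq m_0\leq4\Lambda\sqrt k,\qquad m_\ell=4\Lambda,\qquad\ell\leq\tfrac12\log_2n\leq\Lambda/8 .
\]
The protocol begins by moving all tokens to a small set of nodes.

\begin{lemma}\label{lem:collect}
Outside a negligible event, in $O(n\sqrt k\,\Lambda)$ rounds the nodes can select a set $C_0$ with $|C_0|\leq2m_0$ such that every token is known to some node of $C_0$.
\end{lemma}

\begin{proof}
Let $C_0$ be an $(m_0/n)$-sample, and put $\rho_0=\lceil\Lambda n/m_0\rceil\leq2n/\sqrt k$. By Lemma~\ref{lem:dense}, outside a negligible event, $|C_0|\leq2m_0$ and $C_0$ is $\rho_0$-dense.

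The node with the smallest identifier draws independent functions $g_1,\dots,g_\Lambda$ from a universal family~\cite{CW79} that maps token names to $\{1,\dots,2k\}$. In such a family, two distinct names collide with probability at most $1/(2k)$, and a function is described by $O(\log n)$ bits. The functions are flooded in $O(n\Lambda)$ rounds.

Each pair $(i,b)$ with $1\leq i\leq\Lambda$ and $1\leq b\leq2k$ now gets a slot of $\rho_0$ rounds. In each round of this slot, every node that knows a token with $g_i$-value $b$ broadcasts one such token. The slots take $2k\Lambda\rho_0=O(n\sqrt k\,\Lambda)$ rounds in total.

For each $i$, a given token shares its $g_i$-value with another token with probability less than $1/2$. So, except with probability $2^{-\Lambda}$, it has a slot to itself. In that slot it is flooded for $\rho_0$ rounds from its holders. Since $C_0$ meets every set $F_{t,\rho_0}(v)$, the token reaches $C_0$.
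\end{proof}

For $v\in C_0$, let $S_v$ be the set of tokens that $v$ knows at this point. From now on, tokens are only removed from $S_v$, never added. Define
\[
\mu(\tau)=|\{v\in C_0:\tau\in S_v\}|,\qquad K=\sum_{v\in C_0}|S_v|=\sum_\tau\mu(\tau).
\]
Initially $K\leq n^2$. The multiplicities $\mu(\tau)$ may be very uneven, and the nodes do not know them. The protocol therefore works in \emph{phases}, each of which disposes of the tokens of large multiplicity. A phase is as follows.
\begin{enumerate}
\item Compute an estimate $\widehat K$ of $K$ by Lemma~\ref{lem:count}. If $\widehat K=0$, stop.
\item Form a configuration with centers $C_0$. For each $\tau\in S_v$, the node $v$ makes $16k\Lambda^3$ independent trials, each with success probability $1/\widehat K$. It adds one copy of $\tau$ to its list for each success.
\item Run $\Merge(m_0),\Merge(m_1),\dots,\Merge(m_{\ell-1})$ in this order.
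\item Go through the remaining centers in order of identifier. Each deletes the repetitions from its list, announces the new length, and delivers the list to all nodes by Theorem~\ref{thm:single}.
\item Each $v\in C_0$ removes from $S_v$ all tokens delivered in Step 4.
\end{enumerate}

\begin{lemma}\label{lem:phase}
Consider a phase that starts with $K\geq1$. Outside a negligible event, it takes $O(n\sqrt k\,\Lambda^4)$ rounds, it at least halves $K$, and every token that it removes from a set $S_v$ is known to all nodes.
\end{lemma}

\begin{proof}
We condition on the history before the phase, and we discard negligible events as they arise. Call a token \emph{heavy} if $\mu(\tau)\geq K/(2k)$. At least one token is heavy, because $\sum_\tau\mu(\tau)=K$. Let $X_{\mathrm{all}}$ be the set of all tokens.

Step 1 gives $K/2\leq\widehat K\leq2K$ and $\widehat K\geq1$. After Step 2, the count $y(\{\tau\})$ is binomial with mean $16k\Lambda^3\mu(\tau)/\widehat K$. For a heavy token, this mean is at least $4\Lambda^3$. The count $y(X_{\mathrm{all}})$ is binomial with mean at most $32k\Lambda^3$. By Lemma~\ref{lem:chernoff},
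\[
y(\{\tau\})\geq2\Lambda^3\ \text{ for every heavy }\tau,\qquad y(X_{\mathrm{all}})\leq64k\Lambda^3 .
\]

We claim that, after $j$ calls of $\Merge$, there are at most $2m_j$ centers, and each of these counts lies between $(1-4\epsilon)^j$ and $(1+4\epsilon)^j$ times its initial value. This is true for $j=0$. Suppose that it is true for some $j\leq\ell$. Since $4\epsilon\ell\leq1/2$, we have $(1-4\epsilon)^j\geq1/2$ and $(1+4\epsilon)^j\leq2$. Hence
\begin{equation}\label{eq:invariant}
\Lambda^3\leq y(\{\tau\})\leq y(X_{\mathrm{all}})\leq128k\Lambda^3\qquad\text{for every heavy }\tau .
\end{equation}
If $j<\ell$, then $8\Lambda\leq m_j\leq4\Lambda\sqrt k$. So Lemma~\ref{lem:merge} applies to $\Merge(m_j)$, both for $X_{\mathrm{all}}$ and for each heavy singleton. It proves the claim for $j+1$.

By \eqref{eq:invariant} with $j=\ell$, every heavy token is still on some list after Step 3. Step 4 delivers all listed tokens to all nodes, and Step 5 removes exactly these tokens from every $S_v$. At most $k$ tokens remain, each of multiplicity less than $K/(2k)$. So the new value of $K$ is less than half of the old one.

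It remains to count rounds. Step 1 takes $n\Lambda^3$ rounds. Step 3 takes
\[
\sum_{j<\ell}O\bigl(n\sqrt k\,\Lambda^3+m_jn\Lambda^3\bigr)=O\bigl(n\sqrt k\,\Lambda^4\bigr)
\]
rounds, because $\ell\leq\Lambda$ and $\sum_jm_j\leq8\Lambda\sqrt k$. Step 4 involves at most $2m_\ell=8\Lambda$ centers, each with at most $k$ distinct tokens, so it takes $O(n\sqrt k\,\Lambda^2)$ rounds. Steps 2 and 5 are local.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Run the protocol of Lemma~\ref{lem:collect}, and then run phases. Outside a negligible event, Lemmas~\ref{lem:collect} and~\ref{lem:phase} show that, after every phase, each token is either known to all nodes or contained in some $S_v$. They also show that $K=0$ after at most $2\log_2n+1$ phases. At that point every node knows every token, and the next phase stops in Step 1.

The total number of rounds is $O(n\sqrt k\,\Lambda^4\log n)=O(n\sqrt k\log^5n)$. This is below $n^2$, as the lemmas require. Every message holds at most one token and a constant number of identifiers and integers of size $n^{O(1)}$, so it fits the model. Taking $\beta$ large enough makes the failure probability at most $n^{-\gamma}$.
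\end{proof}

\section{Conclusion}

Against an oblivious adversary, distributed token forwarding solves gossip on any sequence of connected graphs in $\widetilde O(n\sqrt k)$ rounds for $k\leq n$. The proof bounds one fixed energy separately in each graph, as is done for random walks with a common stationary distribution. Random landmarks keep the absorbing boundary close to every node, and random sampling makes every delivery useful wherever it occurs.

Three questions remain. First, is the exponent $3/2$ optimal for $k=n$? Offline algorithms that may send different tokens on different edges achieve nearly linear time~\cite{DPRSV13}, so a lower bound in that model has to exploit the limited knowledge of the nodes. Second, can the status step be removed? We use it to give each particle a unique receiver. Third, is subquadratic gossip possible against a weakly adaptive adversary, which sees the states of the nodes before it chooses the graph? Such an adversary can locate the landmarks and keep sources far from sinks.

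\appendix

\section{Tools for key lemmas}\label{app:tools}

The first lemma is the basic flooding bound of~\cite{KLO10}.

\begin{lemma}\label{lem:reach}
The sets $F_{t,r}(v)$ and $B_{t,r}(v)$ have at least $\min\{n,r+1\}$ elements. If some nodes hold $O(\log n)$-bit values, then in $n$ rounds all nodes can learn the smallest value, or learn that there is none.
\end{lemma}

\begin{proof}
The set $F_{t,r}(v)$ is obtained from $\{v\}$ by taking closed neighborhoods in $G_{t+1},\dots,G_{t+r}$, in this order. The set $B_{t,r}(v)$ is obtained in the same way with the order reversed. In a connected graph, taking the closed neighborhood enlarges every nonempty proper subset of $V$. For the second claim, let every node broadcast the smallest value it has seen. This floods the overall minimum.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $L$ be a $q$-sample with $\Lambda/n\leq q\leq1$, and put $\rho=\lceil\Lambda/q\rceil$. Outside a negligible event, $L$ is $\rho$-dense and $qn/2\leq|L|\leq2qn$.
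\end{lemma}

\begin{proof}
The definition of density lists $O(n^3)$ sets. They are determined by the graph sequence, and so they do not depend on $L$. By Lemma~\ref{lem:reach} and connectivity, each has at least $\min\{n,\rho\}\geq\Lambda/q$ elements. So $L$ misses a given one with probability at most $(1-q)^{\Lambda/q}\leq e^{-\Lambda}$. The bounds on $|L|$ follow from Lemma~\ref{lem:chernoff}, since $qn\geq\Lambda$.
\end{proof}

The next lemma uses the order-statistic estimator of Bar-Yossef et al.~\cite{BJKST02}. Similar estimators are used for distributed counting in~\cite{MS08,KLO10}.

\begin{lemma}\label{lem:count}
Suppose that the nodes hold $N\leq n^3$ objects in total, and let $\epsilon=1/\Lambda$. In exactly $n\Lambda^3$ rounds, all nodes can compute a common number $\widehat N$, where $\widehat N=0$ if $N=0$ and $\widehat N\geq1$ otherwise. Outside a negligible event,
\[
(1-\epsilon)N\leq\widehat N\leq(1+\epsilon)N .
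\]
\end{lemma}

\begin{proof}
Put $s=\Lambda^3$ and $U=n^3$. Each object draws an independent uniform key from $\{1,\dots,U\}$. Ties are broken by the identifier of the holder and a local index. With $s$ successive minimum computations, all nodes learn the $s$ smallest keys. If there are fewer than $s$ objects, the nodes learn $N$ and set $\widehat N=N$. Otherwise they set $\widehat N=sU/u$, where $u$ is the $s$-th smallest key.

If $\widehat N>(1+\epsilon)N$, then at least $s$ keys are smaller than $sU/((1+\epsilon)N)$. The number of such keys is binomial with mean at most $s/(1+\epsilon)$. By Lemma~\ref{lem:chernoff}, this event has probability at most $e^{-\Lambda/4}$.

If $\widehat N<(1-\epsilon)N$, then $u>x$, where $x=sU/((1-\epsilon)N)$. This is impossible if $x\geq U$. Otherwise it means that fewer than $s$ keys are at most $x$. The number of such keys is binomial with mean
\[
\frac{N\lfloor x\rfloor}U\geq\frac s{1-\epsilon}-1\geq\Bigl(1+\frac\epsilon2\Bigr)s .
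\]
By Lemma~\ref{lem:chernoff} with $\delta=\epsilon/(2+\epsilon)$, this event has probability at most $e^{-\Lambda/9}$.
\end{proof}

\section{Other tools}

\begin{lemma}[Chernoff bounds; see, e.g., Theorem 1.10.21 in~\cite{DN20}]\label{lem:chernoff}
Let $Z$ be a sum of independent random variables with values in $[0,1]$, and let $\mu^-\leq\E[Z]\leq\mu^+$. For $0\leq\delta\leq1$,
\[
\Pr\bigl[Z\geq(1+\delta)\mu^+\bigr]\leq e^{-\delta^2\mu^+/3},\qquad
\Pr\bigl[Z\leq(1-\delta)\mu^-\bigr]\leq e^{-\delta^2\mu^-/2}.
\]
\end{lemma}

\end{document}
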